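\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\mass}{\mathbf M}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\sA}{\mathsf A}
\newcommand{\sP}{\mathsf P}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cone}{\mathbin{\times\hspace{-0.6em}\times}}
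\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sign}{sign}

\title[Epiperimetric inequality for arbitrary cycles]{The (log-)epiperimetric inequality for arbitrary cycles over smooth and cylindrical cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, at every area-minimizing cone, a localized (log-)epiperimetric inequality for all integral cycles close to the link in the flat norm is equivalent to a \L ojasiewicz inequality, with the same exponent, for area-minimizing currents in an annulus. We deduce the inequality, with its optimal exponent, for multiplicity-one cones with smooth link. In codimension one we obtain it with any multiplicity, and also for a class of cones with non-isolated singularities which contains all cylinders over area-minimizing quadratic cones. All these cones are then unique blow-ups of currents which are almost minimizing at a single point, under a sharp Dini condition on the error.
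\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to prove a (log-)epiperimetric inequality in which the trace is an arbitrary cycle, and the cone may have multiplicity and non-isolated singularities. We first fix the terminology. Throughout, $n\ge2$, $k\ge 1$, $\bC$ is a nonzero $n$-dimensional area-minimizing integral cone without boundary in $\R^{n+k}$, and $\Sigma:=\de(\bC\res B_1)$ is its link. We write $\cF$ for the flat norm. A \emph{trace} is any integral $(n-1)$-cycle $Z$ supported in $\de B_1$. The cone over it is $0\cone Z$, and we set
$$
\cA(Z):=\mass(0\cone Z)-\mass(0\cone\Sigma)=\tfrac1n\big(\mass(Z)-\mass(\Sigma)\big).
$$
Given $\gamma\ge0$, we say that $\bC$ satisfies the \emph{(log-)epiperimetric inequality} $(E_\gamma)$ if there are $\rho\in(0,1)$ and $\eps,\delta>0$ with the following property. For every trace $Z$ with $\cF(Z-\Sigma)\le\delta$ there is an integral current $H$ with $\de H=Z$, $\spt(H-0\cone Z)\subset \overline B_1\setminus B_\rho$ and
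\begin{equation}\label{e:epi}
\mass(H)\le \mass(0\cone Z)-\eps\min\big\{|\cA(Z)|,\,|\cA(Z)|^{1+\gamma}\big\}.
\end{equation}

If $\Sigma$ is a smooth embedded submanifold, we call $\theta\in(0,\frac12]$ \emph{admissible} for $\Sigma$ if
\begin{equation}\label{e:LS}
\big|\cH^{n-1}(\Sigma')-\cH^{n-1}(\Sigma)\big|^{1-\theta}\le C\,\|\vec H_{\Sigma'}\|_{L^2}
\end{equation}
for all $\Sigma'\subset\de B_1$ which are $C^{2,\alpha}$-close to $\Sigma$. Here $\vec H$ is the mean curvature in the sphere. By Simon's theorem \cite{Sim83}, an admissible $\theta$ always exists.

Finally, let $\bC_0\subset\R^{m+1}$ be a non-flat minimizing hypercone with smooth link $\Sigma_0$. Let $\lambda_1<\lambda_2\le\dots$ be the eigenvalues of $-\Delta_{\Sigma_0}-|A_{\Sigma_0}|^2$, with eigenfunctions $\phi_i$, $\phi_1>0$, and put
$$
\alpha_i:=-\tfrac{m-2}2+\sqrt{\tfrac{(m-2)^2}4+\lambda_i}\,.
$$
The cone is \emph{strictly stable} if $\lambda_1>-(m-2)^2/4$, and \emph{strictly minimizing} is meant in the sense of Hardt and Simon \cite{HS}. We call $\bC_0$ \emph{nonresonant} if no $\alpha_i$ is a negative integer and all eigenfunctions with $\alpha_i=0$ come from translations. The quadratic cone $C_{p,q}$ is the minimal hypercone over a product $S^p\times S^q$. It is minimizing exactly when $p+q\ge7$ or it is one of $C_{3,3}$, $C_{2,4}$.

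\begin{theorem}[(Log-)epiperimetric inequality for arbitrary cycles]\label{t:epi}\
\begin{itemize}
\item[(i)] Let $\bC$ have multiplicity one and smooth embedded link, and let $\gamma\in[0,1)$. Then $(E_\gamma)$ holds if and only if $\theta=\frac{1-\gamma}2$ is admissible for $\Sigma$. In particular, it always holds for some $\gamma<1$, and it holds for $\gamma=0$ if and only if $\bC$ is integrable.
\item[(ii)] Let $k=1$ and $\bC=Q\cur{\bC_0\times\R^\ell}$, where $Q\ge1$, $\ell\ge0$ and $\bC_0$ is a minimizing hypercone with smooth link $\Sigma_0$. If $\ell\ge1$, assume that $\bC_0$ is strictly stable, strictly minimizing and nonresonant. Then $(E_{1-2\theta})$ holds for every $\theta$ admissible for $\Sigma_0$.
\item[(iii)] Let $k=1$ and $\bC=Q\cur{C_{p,q}\times\R^\ell}$, with any $Q\ge1$ and $\ell\ge0$. Then $(E_0)$ holds if $p+q\ge7$, and $(E_{1/7})$ holds for $C_{3,3}$ and $C_{2,4}$.
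\end{itemize}
\end{theorem}

Epiperimetric inequalities go back to Reifenberg \cite{Rei} for planes, and to Taylor \cite{Tay} and White \cite{Wh} for two-dimensional cones. For general multiplicity-one cones with smooth link, the logarithmic inequality is due to Engelstein, Spolaor and Velichkov \cite{ESV}, who require the trace to be a small $C^{1,\alpha}$ graph over $\Sigma$. Edelen, Spolaor and Velichkov \cite{EdSV} proved it for small $C^1$ graphs, with a gain for both signs of $\cA$. Part (i) removes the graphicality altogether, with no bound on the mass of the trace, and determines the best exponent in $(E_\gamma)$. We know of no earlier epiperimetric inequality at the cylinders in (ii) and (iii).

Theorem \ref{t:epi} rests on a principle which is valid for every cone. Write $A_\rho:=B_1\setminus\overline B_\rho$. We say that $\bC$ satisfies the \emph{\L ojasiewicz inequality in annuli} $(L_\gamma)$ if there are $\rho\in(0,1)$ and a radial function $0\le\psi\in C_c(A_\rho)$, $\psi\not\equiv0$, with the following property. Whenever $T_j$ are area-minimizing currents without boundary in $A_\rho$, of bounded masses, and $T_j\to\bC$ in $A_\rho$, there is $C$ such that for all large $j$
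\begin{equation}\label{e:L}
\Big|\int\psi\,d\|T_j\|-\int\psi\,d\|\bC\|\Big|^{1+\gamma}\le C\,\be_j^2\,,\qquad \be_j^2:=\int_{A_\rho}|x^\perp|^2\,d\|T_j\|\,.
\end{equation}

\begin{theorem}[Reduction to minimizers]\label{t:equiv}
For every area-minimizing cone $\bC$, with any multiplicities and any singular set, and for every $\gamma\ge0$, the properties $(E_\gamma)$ and $(L_\gamma)$ are equivalent.
\end{theorem}

\begin{remark}
Logarithmic epiperimetric inequalities are derived from \L ojasiewicz inequalities in \cite{ESV,CSV,EdSV} by flowing the trace in a function space. The proof of Theorem \ref{t:equiv} uses neither a flow nor a parametrization.

Our verification of $(L_\gamma)$, on the other hand, builds on the uniqueness theory for minimal surfaces. This theory is due to Allard and Almgren \cite{AA} and Simon \cite{Sim83} for smooth links. For cylinders it is due to Simon \cite{Sim94}, Sz\'ekelyhidi \cite{Sz}, Firester, Tsiamis and Wang \cite{FTW}, Lihn \cite{Lihn}, and Huang and Zhao \cite{HZ}. In particular, the obstruction computed in Subsection \ref{ss:res} is that of \cite{Lihn,HZ}, and the exponent $1/7$ was found in \cite{HZ}. Non-integrable cross-sections are handled with the same reference cones as in the work of Fang and Han \cite{FH} on mean curvature flow. All these works use an equation, which almost minimizers do not satisfy.
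\end{remark}

\begin{remark}
The inequality of \cite{ESV} is stated for stationary cones. If a cone is not minimizing, then \eqref{e:epi} holds trivially with $\gamma=0$ and a competitor of unrestricted support, since one gains a fixed amount. This is why we only consider minimizing cones.

We do not prove that \emph{every} minimizing cone satisfies $(E_\gamma)$ for some $\gamma<1$, which would settle the uniqueness of tangent cones in general. For instance, higher multiplicity in higher codimension is covered by Theorem \ref{t:equiv} but not by Theorem \ref{t:epi}.
\end{remark}

Since $(E_\gamma)$ needs no regularity of the trace, it applies to currents which are almost minimizing only in the balls centered at one point.

\begin{definition}[Almost minimizers at a point]\label{d:alm}
Let $\omega:(0,1]\to[0,\infty)$ be nondecreasing, with $\omega(0^+)=0$. An $n$-dimensional integral current $T$ without boundary in $B_1$ is \emph{$\omega$-minimizing at $0$} if
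$$
\|T\|(B_r)\le\|T+\de S\|(B_r)+\omega(r)\,r^n
$$
whenever $r<1$ and $S$ is an integral $(n+1)$-current supported in $B_r$. We denote by $T_r$ the image of $T$ under $x\mapsto x/r$.
\end{definition}

\begin{theorem}[Uniqueness of the blow-up under a sharp Dini condition]\label{t:uniq}
Let $T$ be $\omega$-minimizing at $0$, with
\begin{equation}\label{e:dini}
\int_0^1\frac{\sqrt{\omega(r)}}r\,dr<\infty\,.
\end{equation}
If one blow-up $\bC$ of $T$ at $0$ satisfies $(E_\gamma)$ for some $\gamma<1$, then $T_r\to\bC$ as $r\to0$. If moreover $\omega(r)\le Cr^\alpha$ for some $\alpha>0$, then for small $r$
$$
\cF\big((T_r-\bC)\res B_1\big)\le
\begin{cases}C\,|\log r|^{-\frac{1-\gamma}{2\gamma}}&\mbox{if }\gamma>0,\\
C\,r^{c}\ \mbox{ for some }c>0&\mbox{if }\gamma=0.\end{cases}
$$
Conversely, if \eqref{e:dini} fails, then every $\bC$ is one of infinitely many blow-ups of some current which is $\omega$-minimizing at $0$.
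\end{theorem}

The corresponding results in \cite{ESV}, and in \cite{DSS} for $n=2$, assume a power gauge in all balls near the point.

\begin{corollary}[Uniqueness for hypersurfaces]\label{c:hyp}
Let $k=1$ and let $T$ be $\omega$-minimizing at $0$, with \eqref{e:dini}. Then the blow-up of $T$ at $0$ is unique if $n\le7$, and also if some blow-up is a multiple of a rotated cylinder $C_{p,q}\times\R^\ell$.
\end{corollary}

\subsection{Idea of the proof of Theorem \ref{t:equiv}}
Suppose that no competitor improves on the cone over $Z$ by more than a small amount $\cG$. Let $T$ minimize the area in an annulus, with copies of $Z$ as boundary data on \emph{both} spheres. We show that $\int|x^\perp|^2\,d\|T\|\le C\cG$, and that the mass of $T$ is distributed among the radii like that of the cone, up to an error $C\cG$. Then $(L_\gamma)$ for $T$ gives $|\cA(Z)|^{1+\gamma}\le C\cG$.

The first bound is a self-improvement of minimality. In the variable $t=-\log|x|$, area is the mass in a cylinder with weight $e^{-nt}$. We may stop a competitor at any time and return to $Z$ along its mirror image. Averaging over the stopping time shows that the cone is still almost minimizing for the weight $e^{-\lambda t}$, with $\lambda$ slightly smaller than $n$. After a rescaling of $t$, this says that it remains almost minimizing when radial motion is made slightly cheaper. The difference between the two costs controls $\int|x^\perp|^2$.

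\subsection{Organization of the paper}
Theorem \ref{t:equiv} is proved in Section \ref{s:refl} and Theorem \ref{t:epi} in Section \ref{s:loj}. Section \ref{s:alm} deals with almost minimizers, and the appendix contains the construction of a subcalibration. Our reference for currents is \cite{Sim}.

\section{The (log-)epiperimetric inequality via reflections}\label{s:refl}

\subsection{Preliminaries}
We identify $\R^{n+k}\setminus\{0\}$ with the Riemannian product $\R\times\de B_1$ through $x=e^{-t}z$. The Euclidean mass of an $n$-current $P$ in the product is its \emph{weighted mass} $\int e^{-nt}d\|P\|$. Let $\tau\in[0,1]$ be the length of the component of $\de_t$ normal to $P$, so that $\tau=|x^\perp|/|x|$. The tangential gradient of $t$ has length $\sqrt{1-\tau^2}$, and the projection to $\de B_1$ has Jacobian $\tau$. Hence, where $P$ has no boundary, its slices $Z_t$ are traces for a.e.\ $t$, and
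\begin{equation}\label{e:slices}
\mass(Z_t)\,dt=t_\sharp\big(\sqrt{1-\tau^2}\,\|P\|\big),\qquad
\cF(Z_{t_2}-Z_{t_1})\le\int_{\{t_1\le t\le t_2\}}\tau\,d\|P\|\,.
\end{equation}

A \emph{path of length $L$ from $Z$} is an integral current $P$ supported in $[0,L]\times\de B_1$ with $\de P=\cur L\times Z'-\cur0\times Z$ for some trace $Z'$. It is a \emph{loop} if $Z'=Z$. We associate with $P$ the signed measure
$$
\mu_P:=t_\sharp\|P\|-\mass(Z)\,dt\quad\mbox{on }[0,L],
$$
and we define the \emph{gain}
$$
\cG_L(Z):=-\min\Big\{\int e^{-nt}\,d\mu_P\,:\,P\mbox{ is a loop of length $L$ from }Z\Big\}.
$$
The minimum exists by the compactness theorem. Since a loop can be prolonged by a cylinder over $Z$, the gain is nonnegative and nondecreasing in $L$. Up to orientation, loops are the parts in $\overline B_1\setminus B_\rho$ of the competitors allowed in $(E_\gamma)$, with $\rho=e^{-L}$. Thus \eqref{e:epi} means
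\begin{equation}\label{e:epi2}
\cG_L(Z)\ge\eps\min\big\{|\cA(Z)|,|\cA(Z)|^{1+\gamma}\big\}.
\end{equation}

Every trace $Y$ bounds an integral current in $\de B_1$ of mass at most $C\cF(Y)$. Indeed, write $Y=Y'+\de V$ with supports in $\overline B_1$, and project $0\cone Y'+V$ onto $\de B_1$ from a suitable point of $B_{1/2}$, as in the deformation theorem. So there is a loop which jumps from $Z$ to $\Sigma$ at $t=0$ and back at $t=L$, and it gives
\begin{equation}\label{e:jump}
\cG_L(Z)\ge(1-e^{-nL})\,\cA(Z)-C\,\cF(Z-\Sigma).
\end{equation}

We use the monotonicity formula in the following form.

\begin{lemma}\label{l:mono}
Let $P$ be an integer rectifiable current of finite mass in $[0,L]\times\de B_1$, stationary for the weighted mass in $\{0<t<L\}$. Then there is a constant $\vartheta$ such that $t_\sharp\|P\|-\vartheta\,dt$ has total variation at most $(1+nL)\int\tau^2d\|P\|$ on $[0,L]$.
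\end{lemma}

\begin{proof}
For $\varphi\in C^1_c(0,L)$, the variation along $e^{nt}\varphi(t)\de_t$ gives $\int\big(\varphi'(1-\tau^2)-n\varphi\tau^2\big)d\|P\|=0$. Hence on $(0,L)$ the measure $t_\sharp((1-\tau^2)\|P\|)$ has a monotone density, whose oscillation is at most $n\int\tau^2d\|P\|$. It has no atoms at $0$ or $L$, because $\tau=1$ at $\|P\|$-a.e.\ point there.
\end{proof}

\subsection{Reflection Lemma}
The following is the main estimate of the paper. It makes no assumption on $Z$ or $P$.

\begin{lemma}[Reflection Lemma]\label{l:refl}
For every trace $Z$ and every path $P$ of length $L$ from $Z$,
\begin{equation}\label{e:refl}
\tfrac14e^{-2nL}\int\tau^2\,d\|P\|\le\int e^{-nt}\,d\mu_P+C(n,L)\,\cG_{3L}(Z).
\end{equation}
\end{lemma}

\begin{proof}
Define $\sigma\in(1,\sqrt2)$ by $1-\sigma^{-2}=\frac12e^{-nL}$, and put $\lambda:=n/\sigma$ and $L':=\sigma L$. Let $P'$ be the image of $P$ under $(t,z)\mapsto(\sigma t,z)$, which is a path of length $L'$ from $Z$. The tangential Jacobian of this map is
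$$
\sqrt{\sigma^2(1-\tau^2)+\tau^2}\le\sigma\big(1-\tfrac12(1-\sigma^{-2})\tau^2\big).
$$
Therefore
\begin{equation}\label{e:stretch}
\frac1\sigma\int e^{-\lambda t}\,d\mu_{P'}\le\int e^{-nt}\,d\mu_P-\tfrac14e^{-2nL}\int\tau^2\,d\|P\|\,,
\end{equation}
and it remains to bound the left-hand side from below.

For a.e.\ $s\in(0,L')$, and for $s=L'$, the restriction of $P'$ to $\{t\le s\}$ is a path from $Z$. Subtracting from it its image under $(t,z)\mapsto(2s-t,z)$, we obtain a loop from $Z$ of length $2s\le3L$. By the subadditivity of mass,
$$
\int_{[0,s]}\big(e^{-nt}+e^{-n(2s-t)}\big)\,d\mu_{P'}(t)\ge-\cG_{3L}(Z),
$$
that is,
\begin{equation}\label{e:cosh}
I(s):=\int_{[0,s]}\cosh\big(n(s-t)\big)\,d\mu_{P'}(t)\ge-\tfrac12e^{ns}\,\cG_{3L}(Z).
\end{equation}
Let $p(s):=\frac{n^2}\lambda\big(e^{-nL}-(1-\sigma^{-2})e^{-\lambda s}\big)$, which is positive by the choice of $\sigma$. We claim that
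\begin{equation}\label{e:weights}
e^{-\lambda t}=e^{-nL}\cosh\big(n(L'-t)\big)+\int_t^{L'}\cosh\big(n(s-t)\big)\,p(s)\,ds\qquad\mbox{on }[0,L'].
\end{equation}
Call $w(t)$ the right-hand side, and $v(t)$ the same expression with $\sinh$ in place of $\cosh$. Then
$$
w'=-nv-p,\qquad v'=-nw,\qquad w(L')=e^{-nL},\qquad v(L')=0.
$$
Since $\lambda L'=nL$, the pair $e^{-\lambda t}$, $\frac n\lambda(e^{-\lambda t}-e^{-nL})$ solves the same problem, which proves \eqref{e:weights}. By Fubini's theorem and \eqref{e:cosh},
$$
\int e^{-\lambda t}\,d\mu_{P'}=e^{-nL}I(L')+\int_0^{L'}I(s)\,p(s)\,ds\ge-C(n,L)\,\cG_{3L}(Z).
$$
Together with \eqref{e:stretch}, this is \eqref{e:refl}.
\end{proof}

\begin{corollary}\label{c:loop}
If $P$ is an optimal loop of length $L$ from $Z$, then
$$
\int\tau^2\,d\|P\|+|\mu_P|([0,L])\le C(n,L)\,\cG_{3L}(Z).
$$
\end{corollary}

\begin{proof}
We have $\int e^{-nt}d\mu_P=-\cG_L(Z)\in[-\cG_{3L}(Z),0]$. So Lemma \ref{l:refl} bounds the first term. By Lemma \ref{l:mono}, $\mu_P$ differs from $(\vartheta-\mass(Z))\,dt$ by at most $C\cG_{3L}(Z)$ in total variation. Integrating $e^{-nt}$ against both measures gives $|\vartheta-\mass(Z)|\le C\cG_{3L}(Z)$.
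\end{proof}

\subsection{Proof of Theorem \ref{t:equiv}}
For a radial function $\psi$ put $c_\psi:=\int\psi(r)r^{n-1}dr$.

\medskip\noindent\textbf{Step 1: $(L_\gamma)$ implies $(E_\gamma)$.}
Let $\rho=e^{-L}$ and $\psi$ be given by $(L_\gamma)$. If $(E_\gamma)$ fails, there are traces $Z_j$ with $\cF(Z_j-\Sigma)\to0$ and
\begin{equation}\label{e:contra}
\cG_j:=\cG_{3L}(Z_j)<\tfrac1j\min\big\{|\cA(Z_j)|,|\cA(Z_j)|^{1+\gamma}\big\}.
\end{equation}
By \eqref{e:jump}, $\limsup\cA(Z_j)\le0$. By the lower semicontinuity of mass, $\cA(Z_j)\to0$, and so $\cG_j\to0$.

Let $P_j$ be an optimal loop of length $L$ from $Z_j$. The masses of $P_j$ and $\de P_j$ are bounded. So a subsequence converges to a loop $P$ from $\Sigma$, with $\int e^{-nt}d\mu_P\le0$. Since $\bC$ is minimizing, $\cG_{3L}(\Sigma)=0$, and Lemma \ref{l:refl} gives $\tau=0$ on $P$. Hence $P=\cur{0,L}\times\Sigma$.

Thus the $P_j$ define area-minimizing currents $T_j$ in $A_\rho$ which converge to $\bC$. By Corollary \ref{c:loop},
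$$
\be_j^2\le C\cG_j\qquad\mbox{and}\qquad\int\psi\,d\|T_j\|-\int\psi\,d\|\bC\|=n\,c_\psi\,\cA(Z_j)+O(\cG_j).
$$
Now \eqref{e:L} gives $|\cA(Z_j)|^{1+\gamma}\le C\cG_j$, contradicting \eqref{e:contra}.

\medskip\noindent\textbf{Step 2: $(E_\gamma)$ implies $(L_\gamma)$.}
Let $L$ be as in \eqref{e:epi2}. We prove \eqref{e:L} in the annulus $\{0<t<2L+3\}$, for any $\psi$. Since the masses are bounded, we may assume $\be_j\le1$. Let $P$ correspond to $T_j$, with $j$ large, and let $\vartheta$ be given by Lemma \ref{l:mono}.

By \eqref{e:slices}, $\int|\mass(Z_t)-\vartheta|\,dt\le C\be_j^2$. Since $T_j\to\bC$ locally in the flat norm, $\int_1^2\cF(Z_t-\Sigma)\,dt\to0$ as $j\to\infty$. So there is a generic $s\in(1,2)$ such that $Z:=Z_s$ satisfies
$$
|\mass(Z)-\vartheta|\le C\be_j^2\qquad\mbox{and}\qquad\cF(Z-\Sigma)\le\delta.
$$
Compress $P\res\{s<t<s+2L\}$ affinely in $t$ onto $[s+L,s+2L]$, and fill $[s,s+L]$ with a translate of an optimal loop of length $L$ from $Z$. The compression has Jacobian at most $\frac12+\tau^2$. By Lemma \ref{l:mono}, the weighted mass of this competitor in $\{s\le t\le s+2L\}$ is at most
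$$
\vartheta\int_s^{s+2L}e^{-nt}\,dt-e^{-ns}\cG_L(Z)+C\be_j^2,
$$
while that of $P$ is at least $\vartheta\int_s^{s+2L}e^{-nt}dt-C\be_j^2$. Since $P$ is minimizing, $\cG_L(Z)\le C\be_j^2$. Then \eqref{e:epi2} gives $|\cA(Z)|^{1+\gamma}\le C\be_j^2$. Finally, $\int\psi\,d\|T_j\|-\int\psi\,d\|\bC\|=nc_\psi\cA(Z)+O(\be_j^2)$, and \eqref{e:L} follows. \qed

\section{\L ojasiewicz inequalities in annuli}\label{s:loj}

In this section we prove Theorem \ref{t:epi}. By Theorem \ref{t:equiv}, apart from the converse statements in (i), it suffices to verify $(L_\gamma)$. We put $U_s:=B_{e^s}\setminus\overline B_{e^{-s}}$. After a dilation we work with minimizers in $U_6$, and $\be_j$ is computed in $U_6$. We fix a smooth radial $\psi\ge0$, compactly supported in $U_3$ and equal to $1$ on $U_2$. As before, we may assume $\be_j\le1$.

\subsection{Preliminaries}\label{ss:prel}
We recall the Lyapunov--Schmidt reduction for a smooth minimal link $\Sigma$; see \cite{Sim83} or \cite[Appendix A]{ESV}. Let $\cK$ be the kernel of the Jacobi operator of $\Sigma$ in the sphere. For small $a\in\cK$ there are smooth normal graphs $\Sigma_a$ over $\Sigma$, which depend analytically on $a$ and have graph function $a+O(|a|^2)$, with the following property. If $\sA(a)$ is the area of $\Sigma_a$ minus that of $\Sigma$, then the $L^2(\Sigma)$-gradient of the area at $\Sigma_a$ is $\nabla\sA(a)\in\cK$. In particular, for admissible $\theta$,
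\begin{equation}\label{e:finite}
|\sA(a)|^{1-\theta}\le C|\nabla\sA(a)|.
\end{equation}
The cone is integrable if and only if $\sA\equiv0$ (see \cite{AS} and \cite[Lemma 2.3]{ESV}), and in that case $\theta=\frac12$ is admissible (see \cite[Section 3.14]{Sim96}).

In codimension one, multiplicity plays no role.

\begin{lemma}\label{l:mult}
Let $k=1$ and $\bC=\de\cur K$. Suppose that \eqref{e:L} holds whenever $T_j=\de\cur{E_j}$, where the sets $E_j$ minimize the perimeter in $U_6$ and $E_j\to K$. Then $Q\bC$ satisfies $(L_\gamma)$ for every $Q\ge1$.
\end{lemma}

\begin{proof}
Let $T_j\to Q\bC$. Since $U_6$ is simply connected, $T_j$ is the boundary of an integer-valued $BV$ function $g_j$. After adding integer constants, $g_j\to Q\mathbf 1_K$ in $L^1$. The sets $E_j^i:=\{g_j\ge i\}$ minimize the perimeter, and $\|T_j\|=\sum_i\|\de\cur{E^i_j}\|$; see \cite[\S27, \S37]{Sim}. For $1\le i\le Q$ we have $E^i_j\to K$. By the density estimates, the other boundaries miss $U_3$ when $j$ is large. It remains to add the $Q$ inequalities.
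\end{proof}

\subsection{Cones with smooth link}
We prove Theorem \ref{t:epi}(i). By Lemma \ref{l:mult}, this also gives the case $\ell=0$ of (ii).

\medskip\noindent\textbf{Step 1: sufficiency.}
Let $\theta$ be admissible and $T_j\to\bC$. By Allard's theorem \cite{All1}, in $U_5$ the current $T_j$ is the graph of a section $u_j(t,z)$ of the normal bundle of $\Sigma$, and $u_j\to0$ smoothly. This section solves a quasilinear elliptic system whose coefficients do not depend on $t$. Hence $\de_tu_j$ solves a homogeneous linear elliptic system with uniformly smooth coefficients. Since $|\de_tu_j|\le C\tau$, interior estimates give $\|\de_tu_j\|_{C^2(U_3)}\le C\be_j$.

When all the derivatives involving $t$ are set to zero, the system reduces to the minimal surface system in the sphere. So for $|t|<3$ the slice $Z_t$ has mean curvature at most $C\be_j$, and \eqref{e:LS} gives $|\mass(Z_t)-\mass(\Sigma)|\le C\be_j^{1/(1-\theta)}$. Integrating in $t$ and using \eqref{e:slices}, we obtain \eqref{e:L} with $1+\gamma=2-2\theta$.

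\medskip\noindent\textbf{Step 2: necessity.}
Fix $\rho=e^{-L}$. By \eqref{e:epi2}, it suffices to show that
\begin{equation}\label{e:upper}
\cG_L(\Sigma')\le C\|\vec H_{\Sigma'}\|_{L^2}^2\qquad\mbox{for $\Sigma'$ close to $\Sigma$ in $C^{2,\alpha}$.}
\end{equation}
The current $\bC\res A_\rho$ is the only minimizer in $\R^{n+k}$ with its boundary. Indeed, replacing it in $\bC$ by another minimizer produces, without cancellation, a minimizing current which equals $\bC$ outside $\overline B_1$ and has at least the density of $\bC$ at $0$. By the monotonicity formula, that current is $\bC$.

Let $H$ be a minimizer with the same boundary as $(0\cone\Sigma')\res A_\rho$. As $\Sigma'\to\Sigma$, it converges to $\bC\res A_\rho$, and so do the masses. By interior and boundary regularity \cite{All1,All2}, $H$ is a graph over $[0,L]\times\Sigma$. Its graph function is $u+\varphi$, where $u(z)$ describes $\Sigma'$, and $\varphi$ is small in $C^1$ and vanishes for $t=0,L$.

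The second variation of $\bC$ is coercive on such sections $\varphi$. This is because stability bounds the Jacobi operator of $\Sigma$ below by $-n^2/4$, while $\int e^{-nt}|\de_t\varphi|^2\ge(\frac{n^2}4+\frac{\pi^2}{L^2})\int e^{-nt}|\varphi|^2$. Taylor's formula at $u$ now gives
$$
-\cG_L(\Sigma')\ge\mass(H)-\mass\big((0\cone\Sigma')\res A_\rho\big)\ge c\|\varphi\|_{H^1}^2-C\|\vec H_{\Sigma'}\|_{L^2}\|\varphi\|_{L^2},
$$
and \eqref{e:upper} follows.

Finally, if $\bC$ is not integrable, then $\sA$ vanishes at $0$ to some finite order $p\ge3$. Along a generic line, \eqref{e:finite} forces $\theta\le1/p$. So $(E_0)$ fails. \qed

\subsection{Estimates near a cylinder}
From now on $\ell\ge1$, $n=m+\ell$, and $\bC_0=\de K_0$ is strictly stable and strictly minimizing. By Lemma \ref{l:mult} we may take $\bC=\bC_0\times\R^\ell$ and work with boundaries. We write $X=(x,y)\in\R^{m+1}\times\R^\ell$, $r=|x|$ and $R=|X|$.

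Apply the reduction of Subsection \ref{ss:prel} to $\Sigma_0$. Here $\cK$ is spanned by the $\phi_i$ with $\alpha_i=1$. Let $\Psi_a$ be one-homogeneous diffeomorphisms of $\R^{m+1}\setminus\{0\}$, depending smoothly on $a$, which preserve $r$ and map $\Sigma_0$ onto $\Sigma_a$, with $\Psi_0=\mathrm{Id}$. Let $f_0$ be one-homogeneous and smooth away from $0$, negative in $K_0$, positive outside $\overline K_0$, and equal to the signed distance in a conical neighborhood of $\bC_0$. For small $a$ we set
$$
f:=f_0\circ\Psi_a^{-1},\qquad K:=\{f<0\}\times\R^\ell,\qquad\bC^a:=\de K,\qquad h:=|\nabla\sA(a)|.
$$
The mean curvature of $\bC^a$ is $O(h/r)$. Below, constants do not depend on $a$. The next lemma is proved in the appendix.

\begin{lemma}[Subcalibration]\label{l:sub}
For small $a$ there is a smooth zero-homogeneous vector field $\xi$ on $\R^{m+1}\setminus\{0\}$ with the following properties: $|\xi|\le1$, $|\xi|=1$ on $\{|f|<cr\}$, $\xi=\nabla f/|\nabla f|$ on $\{f=0\}$, $|D\xi|\le C/r$, and
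\begin{equation}\label{e:sub}
c\,\frac{|f|}{r^2}-C\,\frac hr\le\sign(f)\dive\xi\le C\,\frac{|f|}{r^2}+C\,\frac hr\,.
\end{equation}
\end{lemma}

We regard $f$ and $\xi$ as defined on $\R^{n+1}$ and independent of $y$. Note that $|x\cdot\xi|\le C|f|$, since $x\cdot\xi$ is Lipschitz and vanishes on $\bC^a$. Given a set $E$ which minimizes the perimeter in $U_6$, with boundary $M$ and outer normal $\nu$, we put
$$
D(U):=\int_{(E\triangle K)\cap U}|f|\,dX,\qquad\be^2:=\int_{M\cap U_6}(X\cdot\nu)^2,\qquad[g]:=\int_Mg-\int_{\bC^a}g\,.
$$

\begin{proposition}[Area and Hardy estimates]\label{p:hardy}
For all such $E$ and all small $a$,
$$
D(U_5)+\big|[\psi]\big|+\int_{(E\triangle K)\cap U_2}\frac{|f|}{r^2}\,dX\le C\big(D(U_2)+h^2+\be^2\big).
$$
\end{proposition}

\begin{proof}
\textbf{Step 1: local estimate.} Let $B$ be a ball with center $X_0\in U_4$ and radius $r_0/8$, where $r_0=|x_0|>0$. We claim that
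$$
\int_{M\cap B}\big(f^2+r^2(1-\xi\cdot\nu)\big)\le C\big(D(2B)+h^2r_0^{n+2}\big).
$$
By scaling, let $r_0=1$. If $D(2B)$ exceeds a small constant, the claim follows from $\cH^n(M\cap B)\le C$. Otherwise $E$ is close to $K$ in $L^1(2B)$. By the density estimates and $\eps$-regularity, $M\cap\frac32B$ then lies in the normal graph over $\bC^a$ of a function $u$ of small $C^{2,\alpha}$ norm, with $\int u^2\le CD(2B)$. The minimal surface equation is a linear elliptic equation for $u$ with right-hand side $O(h)$, and the integrand is at most $C(u^2+|\nabla u|^2)$. So the claim follows from interior estimates. Summing over a Whitney covering of $U_s\setminus\{r=0\}$ gives
\begin{equation}\label{e:whitney}
\int_{M\cap U_s}\big(f^2+r^2(1-\xi\cdot\nu)\big)\le C\big(D(U_{s+1})+h^2\big),\qquad s=1,\dots,4.
\end{equation}

\smallskip\noindent\textbf{Step 2: comparison of annuli.} For a suitable constant $c_0>0$ there is a Lipschitz function $\varphi(R)$, vanishing outside $U_5$, with $(n+2)\varphi+R\varphi'=\mathbf 1_{U_5}-c_0\mathbf 1_{U_1}$. Since $X\cdot\nabla f=f$, the first variation of $M$ along $f^2\varphi X$ gives
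$$
\int_{M\cap U_5}f^2-c_0\int_{M\cap U_1}f^2=\int_M\Big(f^2\frac{\varphi'}R(X\cdot\nu)^2+2f\varphi\,(\nabla f\cdot\nu)(X\cdot\nu)\Big).
$$
By Young's inequality and \eqref{e:whitney},
$$
\int_{M\cap U_5}f^2\le C\Gamma,\qquad\mbox{where }\Gamma:=D(U_2)+h^2+\be^2.
$$
Next, $\mathbf 1_E-\mathbf 1_K=\sign(f)\mathbf 1_{E\triangle K}$. The divergence theorem for $f\varphi X$, applied in $E$ and in $K$, gives $D(U_5)-c_0D(U_1)=\int_Mf\varphi\,X\cdot\nu$. Hence $D(U_5)\le C\Gamma$.

\smallskip\noindent\textbf{Step 3: upper bound for the area.} Let $g$ be a smooth function of $r^2$ and $|y|^2$, supported in $U_3$. The divergence theorem for $g\xi$ gives
\begin{equation}\label{e:calib}
[g]=\int_Mg\,(1-\xi\cdot\nu)+\int_{E\triangle K}\sign(f)\big(g\dive\xi+\nabla g\cdot\xi\big)\,dX.
\end{equation}
The axis $\{r=0\}$ does not contribute, as $\xi$ is bounded and $|D\xi|\le C/r$. We have $|\nabla g\cdot\xi|\le C|x\cdot\xi|\le C|f|$. Moreover, for every fixed $C'$,
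\begin{equation}\label{e:thin}
\int_{U_3\cap\{|f|<C'hr\}}\frac hr\,dX\le Ch^2.
\end{equation}
Take $g:=r^2\psi'(R)/R$. Then \eqref{e:sub}, \eqref{e:whitney} and \eqref{e:thin} show that $|[g]|\le C\Gamma$.

Following Simon \cite{Sim93}, we now use the field $\psi(R)(x,0)$. Its divergence on $M$ is
$$
\psi\,(m+|\nu_y|^2)+g-\frac{\psi'}R(x\cdot\nu)(X\cdot\nu),
$$
where $\nu_y$ is the component of $\nu$ in $\R^\ell$. The field is tangent to $\bC^a$, so $\int_{\bC^a}(m\psi+g)=0$. Therefore
$$
m[\psi]\le-[g]+C\int_{M\cap U_3}|x\cdot\nu|\,|X\cdot\nu|\le C\Gamma.
$$
In the last step we used $|x\cdot\nu|^2\le Cf^2+Cr^2(1-\xi\cdot\nu)$ and \eqref{e:whitney}.

\smallskip\noindent\textbf{Step 4: lower bound for the area.} Take $g=\psi$ in \eqref{e:calib}. By \eqref{e:sub} and \eqref{e:thin},
$$
[\psi]\ge\frac c2\int_{E\triangle K}\psi\,\frac{|f|}{r^2}\,dX-C\Gamma.
$$
Together with Step 3, this completes the proof.
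\end{proof}

Let now $E_j\to K_0\times\R^\ell$ be minimizers in $U_6$, with boundaries $M_j$, and let $a_j\to0$. Away from the axis, $M_j$ is the normal graph over $\bC^{a_j}$ of a function $u_j$, which we pull back to $\bC$ by $\Psi_{a_j}$. We put
$$
\eps_j^2:=D_j(U_2)+h_j^2,\qquad\cL:=\Delta_\bC+|A_\bC|^2.
$$

\begin{lemma}[Blow-up]\label{l:blow}
Suppose that $\eps_j>0$ and $\be_j=o(\eps_j)$. Then a subsequence of $u_j/\eps_j$ converges, locally smoothly in $\bC\cap U_5\setminus\{r=0\}$, to a one-homogeneous Jacobi field $v\not\equiv0$. Moreover $v$ is a finite sum of terms $r^{\alpha_i}p_i(r^2,y)\phi_i$, where the $p_i$ are polynomials.
\end{lemma}

\begin{proof}
By Proposition \ref{p:hardy} and interior estimates, along a subsequence we have $u_j/\eps_j\to v$ and $\nabla\sA(a_j)/\eps_j\to\phi\in\cK$, with $\cL v=\phi/r$. Since $X\cdot\nu/\eps_j\to v-R\,\de_Rv$, the function $v$ is one-homogeneous. The Hardy estimate gives $\int_{\bC\cap U_2}v^2/r^2<\infty$. It also gives $D_j(U_2\cap\{r<\sigma\})\le C\sigma^2\eps_j^2$, so that
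\begin{equation}\label{e:norm}
\frac12\int_{\bC\cap U_2}v^2+\|\phi\|^2_{L^2(\Sigma_0)}=1.
\end{equation}

On one-homogeneous functions, $\cL$ acts as the symmetric operator $\cL_\Sigma:=\Delta_\Sigma+|A_\bC|^2+n-1$ on the regular part of $\Sigma$, and $\cL_\Sigma(r\phi)=0$. Let $\chi_\sigma(r)$ be a standard cutoff, equal to $0$ for $r<\sigma$ and to $1$ for $r>2\sigma$. Then
$$
\int_\Sigma\chi_\sigma\phi^2=\int_\Sigma v\,\cL_\Sigma(\chi_\sigma r\phi)\le C\int_{\Sigma\cap\{r<2\sigma\}}\frac{|v|}r\longrightarrow0\qquad\mbox{as }\sigma\to0.
$$
So $\phi=0$, and $v\not\equiv0$ by \eqref{e:norm}. Finally, a Jacobi field on $\bC\cap B_1$ with $\int v^2/r^2<\infty$ has an expansion in homogeneous Jacobi fields of the form $r^{\alpha_i}p(r^2,y)\phi_i$, with $p$ a polynomial; see \cite{Sim94} and \cite[Section 2.5]{ES}. Only the terms of degree one can occur in $v$.
\end{proof}

\subsection{The nonresonant case}\label{ss:nonres}
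We complete the proof of Theorem \ref{t:epi}(ii). Let $\cJ$ be the span of the functions $r\phi$, with $\phi\in\cK$, and of the products of the coordinates $y_i$ with the components of the normal of $\bC_0$. These are the normal velocities of $\bC$ under changes of $a$ and under the rotations which mix $x$ and $y$. Fix a nonempty open set $\Omega\Subset\bC\cap U_1\setminus\{r=0\}$. By analyticity $\cJ$ embeds in $L^2(\Omega)$, and we fix a continuous projection $\Pi:L^2(\Omega)\to\cJ$.

The convergence of $M_j$ to $\bC$ is smooth near $\overline\Omega$. By the inverse function theorem, we can therefore choose $a_j\to0$ and apply to $E_j$ rotations tending to the identity so that
\begin{equation}\label{e:gauge}
\Pi u_j=0.
\end{equation}
Rotations do not change either side of \eqref{e:L}.

If $\bC_0$ is nonresonant, any field $v$ given by Lemma \ref{l:blow} belongs to $\cJ$. This is incompatible with $v\not\equiv0$ and $\Pi v=0$. Hence $\eps_j\le C\be_j$ for large $j$. The difference $\int_{\bC^a}\psi-\int_\bC\psi$ is a constant multiple of $\sA(a)$. So Proposition \ref{p:hardy} and \eqref{e:finite} yield
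$$
\Big|\int_{M_j}\psi-\int_\bC\psi\Big|\le C\be_j^2+Ch_j^{\frac1{1-\theta}}\le C\be_j^{\frac1{1-\theta}},
$$
which is \eqref{e:L} with $\gamma=1-2\theta$. \qed

\subsection{The quadratic cones}\label{ss:res}
We prove Theorem \ref{t:epi}(iii). The minimizing quadratic cones are strictly stable and strictly minimizing. Their only exponents $\alpha_i\le1$ are $\alpha_1$, $0$ and $1$, and the last two come from translations and rotations; see \cite{HS,Lin,SS}. In particular these cones are integrable. If $p+q\ge7$, then $\alpha_1\in(-2,-1)$. Thus (ii) applies with $\theta=\frac12$ when $p+q\ge7$ or $\ell=0$.

Let then $\ell\ge1$ and let $\bC_0$ be $C_{3,3}$ or $C_{2,4}$, so that $m=7$ and $\alpha_1=-2$. The fields in Lemma \ref{l:blow} are now the sums of an element of $\cJ$ and of
$$
v_\sP:=r^{-2}\sP(y)-\tfrac16\Delta\sP(y),\qquad\sP\mbox{ a homogeneous cubic polynomial}.
$$
We choose $\Pi$ so that it annihilates every $v_\sP$. Since all of $\cJ$ comes from rotations, we can achieve \eqref{e:gauge} with $a_j=0$.

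We need two known facts. First, $\R^8$ is foliated by the Hardt--Simon leaves $S_\lambda$, $\lambda\in\R$, where $S_0=\bC_0$ and $S_\lambda=|\lambda|^{1/3}S_{\sign\lambda}$. For $r\ge C|\lambda|^{1/3}$, the leaf $S_\lambda$ is the normal graph over $\bC_0$ of
\begin{equation}\label{e:leaf}
\zeta_\lambda(r)=\lambda r^{-2}+b_{\sign\lambda}\,\lambda|\lambda|^{1/3}r^{-3}+O(\lambda^2r^{-5}),\qquad\mbox{where }b_++b_-\ne0,
\end{equation}
and the expansion can be differentiated in $r$. See \cite[Proposition 3.3]{Sz} for $C_{3,3}$ and \cite{FTW} for $C_{2,4}$; both cases are recalled in \cite[Section 1.3]{HZ}. Define $\Lambda:=\lambda$ on $S_\lambda\times\R^\ell$. Then $|\Lambda|$ is comparable to $r^2|f|$, and $\Lambda/(r^2f)\to1$ as $f/r\to0$.

Second, we use the non-concentration estimate of Edelen and Sz\'ekelyhidi \cite[Theorem 4.4 and Remark 1.2]{ES}. It holds over every strictly stable and strictly minimizing cone, and we write it as in \cite[Proposition 2.7]{Lihn}. For every $\eta>0$ there are $C_\eta$ and $\kappa\in(0,\frac12)$ with the following property. If $B_s$ is centered on the axis, $M$ is a minimizing boundary in $B_s$, and $|\lambda|+\sup_{M\cap B_s}|\Lambda|\le\kappa s^3$, then
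\begin{equation}\label{e:ES}
\sup_{M\cap B_{s/2}}|\Lambda-\lambda|\le C_\eta\sup_{M\cap B_s\cap\{r\ge\kappa s\}}|\Lambda-\lambda|+\eta\sup_{M\cap B_s}|\Lambda-\lambda|.
\end{equation}

Put $d_j:=D_j(U_5)^{1/2}$, so that $d_j\to0$. We may assume $d_j>0$. In the first two steps $j$ is large and we omit it.

\medskip\noindent\textbf{Step 1: pointwise bounds.}
For $X=(x,y)\in M\cap U_5$, let $s=s(X):=\frac18\dist(X,\de U_5)$, and put $\beta:=\frac{n+2}2$. We claim that
$$
|\Lambda(X)|\le C_\eta\,s^{-\beta}d+\eta\sup_{M\cap B_{2s}(X)}|\Lambda|.
$$
Since $\Lambda$ is bounded in $U_5$, we may assume that $s^{-\beta}d$ is small in terms of $\eta$. Then $M$ is close to $\bC$ at scale $s$ in $B_{4s}(X)$, and interior estimates give $|\Lambda|\le C_\eta s^{-\beta}d$ on $M\cap B_{2s}(X)\cap\{r\ge\kappa s\}$. This proves the claim if $|x|\ge s/2$. If $|x|<s/2$, we apply \eqref{e:ES} with $\lambda=0$ in $B_s((0,y))$.

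On $B_{2s}(X)$ the function $s(\cdot)$ is at least $\frac34s$. So we take $\eta=\frac12(\frac34)^\beta$, multiply the claim by $s^\beta$ and take the supremum over $X$. The last term is absorbed, and we obtain
\begin{equation}\label{e:trap}
|\Lambda|\le Cd\qquad\mbox{on }M\cap U_4.
\end{equation}
For a large constant $\varrho_0$, it follows that $|f|/r$ is small on $M\cap U_4\cap\{r>\frac12\varrho_0d^{1/3}\}$. By $\eps$-regularity, in this region $M$ is locally either empty or a single graph over $\bC$. By connectedness it is a single graph. Scaled Schauder estimates and the minimal surface equation give
\begin{equation}\label{e:graph}
|u|+r|\nabla u|+r^2|\nabla^2u|\le Cd\,r^{-2},\qquad|\cL u|\le Cd^2r^{-7}
\end{equation}
on $G_{\varrho_0}$, where $G_\varrho:=\bC\cap U_3\cap\{r>\varrho d^{1/3}\}$. On the graph we also have $|u-R\de_Ru|\le2|X\cdot\nu|$, so that $\|u-R\de_Ru\|_{L^2(G_{\varrho_0})}\le C\be$.

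\medskip\noindent\textbf{Step 2: the area.}
We now prove the area estimate of \cite{HZ}. Both $M$ and $\bC$ have area $O(d^{7/3})$ in $U_3\cap\{r<2\varrho_0d^{1/3}\}$. On $G_{\varrho_0}$ we expand the area element and $\psi(\sqrt{R^2+u^2})$ to second order. By \eqref{e:graph} the remainder is $O(d^3r^{-9})$, and its integral is $O(d^{7/3})$. Thus
$$
\int_M\psi-\int_\bC\psi=\frac12\int_{G_{\varrho_0}}\Big(\psi\big(|\nabla u|^2-|A_\bC|^2u^2\big)+\frac{\psi'}Ru^2\Big)+O(d^{7/3}).
$$
We integrate by parts. By \eqref{e:graph}, the boundary term and $\int|u\cL u|$ are $O(d^{7/3})$, and $\|u\|_{L^2}\le Cd$. Hence
\begin{equation}\label{e:area}
\Big|\int_M\psi-\int_\bC\psi\Big|\le\Big|\int_{G_{\varrho_0}}\frac{\psi'}{2R}\,u\,(u-R\de_Ru)\Big|+Cd^{7/3}\le C\big(d\,\be+d^{7/3}\big).
\end{equation}

\medskip\noindent\textbf{Step 3: the obstruction.}
We show, by the argument of \cite{Lihn,HZ}, that $d_j^{4/3}\le C\be_j$. If not, $\be_j=o(d_j^{4/3})$ along a subsequence. Then $\eps_j\le d_j\le C\eps_j$ by Proposition \ref{p:hardy}. By Lemma \ref{l:blow} and \eqref{e:gauge}, we may assume that $u_j/d_j\to v=v_\sP$ with $\sP\ne0$.

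Suppose that $X_j\in M_j$ and $X_j\to(0,y)\in U_3$. Apply \eqref{e:ES} with $\lambda=d_j\sP(y)$ in a small ball $B_s((0,y))$. Away from the axis, $\Lambda/d_j$ converges on $M_j$ to $r^2v$, which equals $\sP(y)+O(s)$ in this ball. With \eqref{e:trap} we get
$$
\limsup_j|\Lambda(X_j)/d_j-\sP(y)|\le CC_\eta s+C\eta.
$$
Letting $s\to0$ and then $\eta\to0$, we conclude that $\Lambda(X_j)/d_j\to\sP(y)$. In other words, at distance of order $d_j^{1/3}$ from the axis, $M_j$ is asymptotic to the leaf with parameter $d_j\sP(y)$. Thus, for fixed large $\varrho$, uniformly on $\{r=\varrho d_j^{1/3}\}\cap\spt\psi$,
\begin{equation}\label{e:inner}
d_j^{-1/3}u_j\to\zeta_{\sP(y)}(\varrho),\qquad\de_ru_j\to\zeta_{\sP(y)}'(\varrho).
\end{equation}
The second limit follows from the first and from the bound on $\nabla^2u_j$ in \eqref{e:graph}.

Green's formula on $G_\varrho$ reads
$$
\int_{\bC\cap\{r=\varrho d_j^{1/3}\}}\psi\,(u_j\de_rv-v\,\de_ru_j)=\int_{G_\varrho}\Big(\psi\,v\,\cL u_j-\frac{\psi'}R\,v\,(u_j-R\de_Ru_j)\Big).
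$$
Since $|v|\le Cr^{-2}$, the right-hand side is bounded in absolute value by $Cd_j^{4/3}\varrho^{-2}+C\be_j$. By \eqref{e:inner} and \eqref{e:leaf}, the left-hand side divided by $\cH^6(\Sigma_0)\,d_j^{4/3}$ converges to
$$
\int_{\R^\ell}\psi(|y|)\,\sP\cdot\big(-2\varrho^3\zeta_{\sP}(\varrho)-\varrho^4\zeta'_{\sP}(\varrho)\big)\,dy=\frac{b_++b_-}2\int_{\R^\ell}\psi(|y|)\,|\sP|^{7/3}\,dy+O(\varrho^{-2}).
$$
Here we used that $\sP$ is odd. As $b_++b_-\neq0$ and $\sP\ne0$, this is a contradiction for large $\varrho$.

Hence $d_j\le C\be_j^{3/4}$, and the right-hand side of \eqref{e:area} is at most $C\be_j^{7/4}$. This is \eqref{e:L} with $\gamma=1/7$, and the proof of Theorem \ref{t:epi} is complete. \qed

\section{Almost area-minimizing currents}\label{s:alm}

\subsection{Proof of Theorem \ref{t:uniq}}
Let $P$ be the current in $(0,\infty)\times\de B_1$ corresponding to $T$, with slices $Z_t=\de(T_{e^{-t}}\res B_1)$. Set $\Theta:=\|\bC\|(B_1)$ and
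$$
w(t):=\omega(e^{-t}),\qquad W(t):=e^{nt}\|T\|(B_{e^{-t}})-\Theta,\qquad\Phi(t):=W(t)+n\int_t^\infty w.
$$
The function $w$ is nonincreasing, and \eqref{e:dini} says that $\int_0^\infty\sqrt w<\infty$. Let $L$, $\eps$ and $\delta$ be given by $(E_\gamma)$.

\medskip\noindent\textbf{Step 1: monotonicity.}
By almost minimality, for a.e.\ $t$,
\begin{equation}\label{e:am}
W(t)\le\cA(Z_t)-\cG_L(Z_t)+w(t).
\end{equation}
As measures, $-dW=t_\sharp\|P\|-n(W+\Theta)\,dt$. Using \eqref{e:slices}, \eqref{e:am} and $1\ge\sqrt{1-\tau^2}+\tau^2/2$, we get
\begin{equation}\label{e:dPhi}
-d\Phi\ge n\,\cG_L(Z_t)\,dt+\tfrac12\,t_\sharp(\tau^2\|P\|).
\end{equation}
So $\Phi$ is nonincreasing, $W$ has a limit, and the mass ratios of $T$ are bounded.

Since $\bC$ is a blow-up, $\lim W\ge0$ by lower semicontinuity. By slicing, there are also generic times $t_j\to\infty$ with $\cF(Z_{t_j}-\Sigma)\to0$. Comparing $T$ with the sum of $\bC\res B_1$ and a filling of $Z_{t_j}-\Sigma$, suitably rescaled, gives $W(t_j)\le C\cF(Z_{t_j}-\Sigma)+w(t_j)$. Hence $\Phi$ decreases to $0$. By \eqref{e:dPhi}, the mass bound and the Cauchy--Schwarz inequality,
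\begin{equation}\label{e:length}
\int_{\{s<t\le s'\}}\tau\,d\|P\|\le C\,(1+s'-s)^{1/2}\,\Phi(s)^{1/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: decay.}
Put $\beta(t):=w(t)+n\int_t^\infty w$, which is nonincreasing. By \eqref{e:am}, $\cA(Z_t)\ge\Phi(t)-\beta(t)$. Suppose that $\Phi(s)\le1$ and that $\cF(Z_t-\Sigma)\le\delta$ for a.e.\ $t\in[s,s']$. Then \eqref{e:epi2} and \eqref{e:dPhi} give $-\Phi'\ge n\eps(\Phi-\beta(s))_+^{1+\gamma}$ a.e.\ on $[s,s']$. Therefore
\begin{equation}\label{e:decay}
\Phi(s')\le\beta(s)+\begin{cases}C(s'-s)^{-1/\gamma}&\mbox{if }\gamma>0,\\ e^{-n\eps(s'-s)}&\mbox{if }\gamma=0.\end{cases}
\end{equation}

\medskip\noindent\textbf{Step 3: uniqueness.}
In this step we may assume $\gamma\in(0,1)$, because $(E_0)$ implies $(E_{1/2})$. For $i\ge0$ put $c_i:=\beta(2^{i-1})+C2^{-i/\gamma}$. Since $w$ is nonincreasing, $\beta(2^{i-1})\le C\sum_{l\ge i-1}2^lw(2^l)$, and so
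$$
\sum_i2^{i/2}\sqrt{\beta(2^{i-1})}\le C\sum_i2^{i/2}\sum_{l\ge i-1}2^{l/2}\sqrt{w(2^l)}\le C\sum_l2^l\sqrt{w(2^l)}\le C\int_0^\infty\sqrt w.
$$
As $\gamma<1$, it follows that $\sum_i2^{i/2}\sqrt{c_i}<\infty$.

Let $t_j^*\in[t_j,\infty]$ be maximal such that $\cF(Z_t-\Sigma)\le\delta$ for a.e.\ $t\in(t_j,t_j^*)$. For large $j$, \eqref{e:decay} gives $\Phi(t_j+2^i)\le c_i$ whenever $t_j+2^i\le t_j^*$. We apply \eqref{e:length} on the corresponding intervals $(t_j+2^i,t_j+2^{i+1}]$, on $(t_j,t_j+1]$, and on $(t_j^*,t_j^*+1]$ if $t_j^*$ is finite. This gives
$$
\int_{\{t_j<t<t_j^*+1\}}\tau\,d\|P\|\le C\,\Phi(t_j)^{1/2}+C\sum_i2^{i/2}\min\{c_i,\Phi(t_j)\}^{1/2}.
$$
The right-hand side tends to $0$ as $j\to\infty$, by dominated convergence. In view of \eqref{e:slices}, this forces $t_j^*=\infty$ for large $j$. So $\tau$ is $\|P\|$-integrable, and $\cF(Z_s-\Sigma)\le\int_{\{t>s\}}\tau\,d\|P\|$ for a.e.\ $s$.

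Let $r=e^{-s}$. The current $T_r\res B_1-0\cone Z_s$ bounds the cone over $T_r\res B_1$, whose mass is at most $\int_{B_1}|x^\perp|\,d\|T_r\|\le\int_{\{t>s\}}\tau\,d\|P\|$. Also $\cF(0\cone(Z_s-\Sigma))\le C\cF(Z_s-\Sigma)$. Hence
\begin{equation}\label{e:final}
\cF\big((T_r-\bC)\res B_1\big)\le C\int_{\{t>s\}}\tau\,d\|P\|
\end{equation}
for a.e.\ small $r$, and then for all small $r$ by approximation from below. In particular $T_r\to\bC$.

\medskip\noindent\textbf{Step 4: rates.}
If $\omega(r)\le Cr^\alpha$, then $\beta$ decays exponentially. For large $s$, \eqref{e:decay} on $[s/2,s]$ gives $\Phi(s)\le Cs^{-1/\gamma}$ if $\gamma>0$, and $\Phi(s)\le Ce^{-cs}$ if $\gamma=0$. The stated rates follow from \eqref{e:final}, by summing \eqref{e:length} over the intervals $(2^is,2^{i+1}s]$.

\medskip\noindent\textbf{Step 5: sharpness of the Dini condition.}
We use the classical device of a slow spiral. Suppose that $\int_0^\infty\sqrt w=\infty$. The cone $\bC$ is not invariant under $SO(n+k)$. So there is a coordinate $2$-plane whose rotations $O_\varphi$, $\varphi\in\R$, do not all preserve $\bC$. Put $\varphi(t):=\int_0^t\sqrt{2w/\Theta}$, and let $T$ be the image of $\bC\res B_1$ under the bi-Lipschitz map $(t,z)\mapsto(t,O_{\varphi(t)}z)$.

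In the cylinder, the tangential Jacobian of this map is at most $\sqrt{1+\varphi'(t)^2}\le1+w(t)/\Theta$. Since $w$ is nonincreasing, $\|T\|(B_r)\le(\Theta+\omega(r))r^n$. On the other hand, $T\res B_r$ has the same boundary as a rotated copy of $\bC\res B_r$, so every competitor has mass at least $\Theta r^n$ in $B_r$. Thus $T$ is $\omega$-minimizing at $0$. Since $\varphi'\to0$ and $\varphi\to\infty$, every rotated cone $(O_\varphi)_\sharp\bC$ is a blow-up of $T$. \qed

\subsection{Proof of Corollary \ref{c:hyp}}
Inequality \eqref{e:dPhi} does not use $(E_\gamma)$. It shows that the mass ratios are bounded and that $\int\tau^2d\|P\|<\infty$. So blow-ups exist and are cones. They are minimizing, and the masses converge, because $\omega(0^+)=0$. If one blow-up is zero, then the mass ratios tend to zero and there is nothing to prove.

If $n\le7$, a nonzero minimizing hypercone is smooth away from the origin \cite[\S37]{Sim}. Its link is connected, since two closed minimal hypersurfaces of the sphere always meet. So its multiplicity is constant, and Theorem \ref{t:epi}(ii) applies with $\ell=0$. In the other case Theorem \ref{t:epi}(iii) applies. We conclude by Theorem \ref{t:uniq}. \qed

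\appendix

\section{Construction of the subcalibration}

We prove Lemma \ref{l:sub}. Explicit fields of this kind were used for quadratic cones by De Philippis and Maggi \cite{DM}. Related quantitative inequalities for strictly stable and strictly minimizing cones are due to Niu \cite{Niu}. We need a version which is stable under the perturbation $\Psi_a$.

\smallskip\noindent\emph{Near the cone.} Extend $w:=r^{-(m-2)/2}\phi_1$ from $\bC_0$ to a positive smooth function on $\R^{m+1}\setminus\{0\}$ with the same homogeneity. Put $F:=f/w$, which is homogeneous of degree $m/2$, and $\xi_2:=\nabla F/|\nabla F|$. Then $\dive\xi_2$ is the mean curvature of the level sets of $F$. For $a=0$ these leave $\bC_0$ with normal speed $w$. Hence, on $\bC_0$,
$$
\de_\nu\dive\xi_2=-\frac{(\Delta_{\bC_0}+|A_{\bC_0}|^2)w}w=\Big(\lambda_1+\frac{(m-2)^2}4\Big)\frac1{r^2}>0.
$$
The positivity persists in a fixed conical neighborhood and for small $a$, while $\dive\xi_2=O(h/r)$ on $\{f=0\}$. So there is $\eta>0$ such that $\xi_2$ has all the required properties on $\{|f|\le\eta r\}$.

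\smallskip\noindent\emph{Away from the cone.} We work in $\{f>0\}$; on the other side one argues with $-f$ and $-\xi$. Let first $a=0$. By \cite[Theorems 2.1 and 3.2]{HS}, the set $\{f>0\}$ contains a smooth minimal hypersurface $S$ which meets each of its rays once and transversally. Strict minimality and strict stability give $f\ge cr^{\alpha_1}$ on $S$. Define $G_1$ by $e^{-G_1(x)}x\in S$, and put $G_2:=\frac2m\log F$. Then $G_1-G_2$ is zero-homogeneous, and on the unit sphere
$$
G_1-G_2\le\Big(\frac1{1-\alpha_1}-\frac2m\Big)\log f+C.
$$
Since $0<1-\alpha_1<m/2$, this tends to $-\infty$ as $f\to0$. We can therefore choose a smooth nondecreasing $\chi:\R\to[0,1]$ and $\eta'\in(0,\eta/4)$ such that
$$
\chi(G_1-G_2)=1\ \mbox{ where }\ \tfrac\eta2\le\tfrac fr\le\eta,\qquad\chi(G_1-G_2)=0\ \mbox{ where }\ \eta'\le\tfrac fr\le2\eta',
$$
and such that both identities survive small uniform perturbations of $G_1-G_2$.

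The field $\xi_1:=\nabla G_1/|\nabla G_1|$ is divergence free, and we perturb it to have positive divergence. The function $x\cdot\xi_1$ is a positive Jacobi field on $S$. So we can solve $-(\Delta_S+|A_S|^2)\varphi=1$ on a smooth bounded domain of $S$ containing $S\cap\{f\ge\eta'r/2\}$. The normal graph of a small positive multiple of $\varphi$ has positive mean curvature and is still transversal to the rays. We redefine $G_1$ on $\{f\ge\eta'r\}$ using this graph in place of $S$. Then $\dive\xi_1\ge c/r$ there. This remains true for small $a$, if $G_1$ is replaced by $G_1\circ\Psi_a^{-1}$.

\smallskip\noindent\emph{Gluing.} Let $\xi:=\xi_2$ where $f\le\eta'r$, and $\xi:=\xi_1$ where $f\ge\eta r$. In between, let $\xi:=\chi\,\xi_1+(1-\chi)\,\xi_2$, with $\chi$ evaluated at $G_1-G_2$. Then $\xi$ is smooth and $|\xi|\le1$. In the intermediate region,
$$
\dive\xi=\chi\dive\xi_1+(1-\chi)\dive\xi_2+\chi'\,\big(|\nabla G_1|+|\nabla G_2|\big)(1-\xi_1\cdot\xi_2).
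$$
The last term is nonnegative, which gives the lower bound in \eqref{e:sub}. On $\{f\ge\eta'r\}$, the upper bound and the estimate $|D\xi|\le C/r$ follow from homogeneity. \qed

\end{document}
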